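\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Sth}{S^3}
\newcommand{\Hth}{\mathbb{H}^3}
\newcommand{\GK}{\Gamma_K}
\newcommand{\T}{\mathcal{T}}
\newcommand{\lk}[1]{\overset{#1}{\longleftrightarrow}}

\begin{document}

\title{On a commensurability class containing six knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Reid and Walsh conjectured that at most three hyperbolic knot complements can be pairwise commensurable. We disprove this by exhibiting a commensurability class that contains exactly six. Each of the six decomposes into two regular ideal cubes, two regular ideal tetrahedra and four ideal triangular prisms.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Aitchison and Rubinstein \cite{AR} described two knot complements built from regular ideal dodecahedra. These two manifolds are commensurable, that is, they have a common finite cover. Hoffman \cite{H2} proved by a computer search that no other knot complement is commensurable with them. His theorem verifies one case of a conjecture of Reid and Walsh \cite[Conj.~5.2]{RW}, which asserts that the commensurability class of a hyperbolic knot complement contains at most three knot complements in $\Sth$.

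Infinitely many classes contain three (see \cite{RW,H1}). Boileau, Boyer, Cebanu and Walsh \cite[Thm.~1.2]{BBCW} proved the conjecture for knots without hidden symmetries. Neumann and Reid had conjectured that only the figure 8 knot and the dodecahedral knots have hidden symmetries (see \cite{NR}), and this would have settled the remaining case. DeBlois, Gharagozlou and Hoffman \cite{DGH} recently found four more such knots. Their examples fall into two commensurable pairs, and to our knowledge no class with more than three knot complements was known.

Our main result is a classification like Hoffman's, in a class where the conjectured bound fails.

\begin{thm}\label{mainthm}
There is a commensurability class of hyperbolic $3$-manifolds that contains exactly six knot complements in $\Sth$ up to homeomorphism, and exactly nine up to orientation-preserving homeomorphism. Each decomposes into two regular ideal cubes, two regular ideal tetrahedra and four ideal triangular prisms. In particular, the Reid--Walsh conjecture is false.
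\end{thm}

\begin{proof}
In \S\ref{sect:prelim} we construct a tessellation of $\Hth$ by such polyhedra. Let $\Gamma$ be its group of orientation-preserving symmetries. By Proposition \ref{prop:comm}, $Comm^+(\Gamma)=\Gamma$, so every knot complement commensurable with $\Hth/\Gamma$ covers $\Hth/\Gamma$. By Mostow--Prasad rigidity, two such covers are homeomorphic exactly when their groups are conjugate in $Comm(\Gamma)$. They are homeomorphic preserving orientation exactly when their groups are conjugate in $\Gamma$. Lemma \ref{lem:main} counts these conjugacy classes and gives the numbers of polyhedra.
\end{proof}

By \cite{BBCW}, these knots have hidden symmetries. We do not determine whether the number of knot complements in a commensurability class is bounded, or even always finite.

The rest of the paper proves the two results just quoted, and no step uses a computer. In \S\ref{sect:prelim} we describe the covers of $\Hth/\Gamma$ by permutations, give matrices for $\Gamma$, and find its commensurator. In \S\ref{sect:parabolic} we show that a meridian must be a shortest translation of the cusp, and we turn this condition into a labeling of the cubes. In \S\ref{sect:verify} we list all labelings and decide which give knot complements.

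The plan of listing all possible meridians inside the commensurator is that of \cite{H2}, and Proposition \ref{prop:meridian} is the argument of \cite[Lem.~3.6]{RW} as used there. Covers are also encoded by permutations in \cite{DGH}. The use of horoballs to find a commensurator follows \cite{GHH} and \cite{CCDHMW}.

\section{Preliminaries}\label{sect:prelim}

We use the upper half space model and identify $Isom^+(\Hth)$ with $PGL(2,\mathbb{C})$. For a lattice $G$, the commensurator $Comm(G)$ consists of all isometries $g$ such that $G\cap gGg^{-1}$ has finite index in both $G$ and $gGg^{-1}$. Its orientation-preserving subgroup is $Comm^+(G)$. We need three standard results.
\begin{itemize}
\item If $G$ is arithmetic and not cocompact, then the traces of the squares of its elements, normalized to have determinant one, lie in an imaginary quadratic field \cite[Thm.~8.2.3]{MR}.
\item If $G$ is not arithmetic, then $Comm(G)$ is discrete and contains $G$ with finite index (Margulis, see \cite[Thm.~10.3.5]{MR}).
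\item A closed simply connected $3$-manifold is $\Sth$ (Perelman, see \cite{MT}).
\end{itemize}

\subsection{Polyhedra and gluings}\label{sect:gluings}
In the boundary sphere of the Klein model, inscribe a cube, a regular tetrahedron, and a right triangular prism with all edges of equal length. These are our ideal polyhedra. Their faces are ideal triangles and regular ideal squares. The three edges of the prism that join its two triangles are \emph{lateral edges}, and the other six are \emph{base edges}.

Place horoballs at the vertices of one of these polyhedra, all at the same distance from its center. If two of them are at signed distance $d$, then $e^{d/2}$ is proportional to the Euclidean distance between the two vertices. We may therefore choose the horoballs to be tangent along every edge, and then all other pairs are disjoint. A corner of a triangle cuts out a horocyclic arc of length $1$, and a corner of a square cuts out one of length $\sqrt2$. So the cross sections at the vertices are Euclidean triangles with sides
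$$(\sqrt2,\sqrt2,\sqrt2),\qquad (1,1,1),\qquad (\sqrt2,\sqrt2,1)$$
for the cube, tetrahedron and prism respectively. The dihedral angles of the cube and tetrahedron are $\pi/3$. Those of the prism are $\theta=\arccos(3/4)$ at lateral edges and $(\pi-\theta)/2$ at base edges.

All our cubes are oriented, with vertices colored alternately white and black. The standard cube has white vertices $1,3,6,8$, black vertices $2,4,5,7$, and oriented faces
$$1234,\quad 2156,\quad 3267,\quad 4378,\quad 1485,\quad 8765 .$$
We write $vw$ for the unoriented edge joining $v$ and $w$. The edges at a vertex are cyclically ordered, each being followed by the next side of an oriented face (see Figure \ref{fig:orders}).

\begin{figure}[ht]
\begin{tabular}{|c|c||c|c|}
\hline
white vertex & cyclic order & black vertex & cyclic order\\
\hline
1 & $14,\ 12,\ 15$ & 2 & $12,\ 23,\ 26$\\
3 & $23,\ 34,\ 37$ & 4 & $34,\ 14,\ 48$\\
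6 & $56,\ 26,\ 67$ & 5 & $15,\ 56,\ 58$\\
8 & $78,\ 48,\ 58$ & 7 & $67,\ 37,\ 78$\\
\hline
\end{tabular}
\caption{\label{fig:orders} The edges at each vertex of the standard cube.}
\end{figure}

A \emph{numbering} of a cube is an identification with the standard cube that preserves orientation and colors. The rotations preserving colors act simply transitively on the edges, so a numbering is fixed by giving any one edge any one name. We will use the half turn $\phi$ and the reflection $\rho$, which act on vertices by
$$\phi=(1\,3)(2\,4)(5\,7)(6\,8),\qquad \rho=(1\,4)(2\,3)(5\,8)(6\,7).$$

Two opposite sides of each oriented face run from black to white. We call them its \emph{lateral sides}. Every edge is a lateral side of exactly one face, so exchanging the two lateral sides of each face defines an involution on edges:
$$f=(14\ \ 23)(12\ \ 56)(26\ \ 37)(34\ \ 78)(15\ \ 48)(58\ \ 67).$$

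Let $\Omega$ be the set of edges of finitely many cubes, and let $\sigma$ be an involution of $\Omega$ without fixed points. We will identify $e$ with $\sigma(e)$, matching the white end of each to the black end of the other. Thus $e\in\Omega$ also names an \emph{edge-end} of the result: the white end of $e$, which is the black end of $\sigma(e)$. Let $X(e)$ be the edge following $e$ at its white vertex, and $Z'(e)$ the edge following $e$ at its black vertex. Composing from right to left, put
$$Z=\sigma Z'\sigma,\qquad Y=(XZ)^{-1}.$$
On edge-ends, $X$ rotates about white vertices and $Z$ rotates about black vertices. We call $\sigma$ a \emph{gluing} if it connects all the cubes and satisfies:
\begin{itemize}
\item[(G1)] every orbit of $\langle\sigma,f\rangle$ has six elements;
\item[(G2)] every cycle of $Y$ has length three.
\end{itemize}

A gluing determines a manifold $M_\sigma$ as follows. An orbit of $\langle\sigma,f\rangle$ consists of the lateral sides of three faces. Attach a prism to these faces by orientation-reversing isometries, so that $e$ and $\sigma(e)$ go to the same lateral edge. At a prism vertex whose lateral edge-end is $d$, the two base edge-ends are then
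\begin{equation}\label{eq:corner}
X(d)\quad\text{and}\quad Z^{-1}(d)=YX(d).
\end{equation}
The triangles of the prisms fit together into a closed oriented surface, punctured at its vertices. By \eqref{eq:corner} these vertices correspond to the cycles of $Y$. By (G2) they all have valence three, so each component of the surface is the boundary of a tetrahedron. Fill in these tetrahedra.

The cells around every edge are now, in cyclic order,
\begin{equation}\label{eq:edge}
\text{cube, prism (lateral), cube, prism (base), tetrahedron, prism (base).}
\end{equation}
Their angles sum to $3\cdot\frac{\pi}{3}+\theta+(\pi-\theta)=2\pi$. The face identifications match the horoballs, so the cusp cross sections are flat tori. Hence $M_\sigma$ is a complete oriented hyperbolic manifold of finite volume. If it has $n$ cubes, then it has $2n$ prisms and $n$ tetrahedra. Explicit gluings are given in \S\ref{sect:verify}.

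Lift the cells of $M_\sigma$ to a tessellation $\T$ of $\Hth$. Each cell determines its neighbors, together with the colors on any neighboring cube. So an orientation-preserving isometry that takes one colored cube to another carries the whole tessellation along. It follows that $\T$ does not depend on $\sigma$. It also follows that the group $\Gamma$ of orientation-preserving symmetries of $\T$ acts simply transitively on edge-ends. Conversely, the quotient of $\T$ by a torsion-free subgroup of finite index in $\Gamma$ is described by a gluing. Thus isomorphism classes of gluings correspond to conjugacy classes of such subgroups, and the index of the subgroup is $|\Omega|$.

The reflection $\rho$ exchanges the colors and commutes with $f$. So applying $\rho$ to every cube turns a gluing into a gluing of the mirror image manifold. In particular, $\T$ has an orientation-reversing symmetry.

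\subsection{A representation and the commensurator}\label{sect:rep}
Let $\omega=e^{i\pi/3}$ and $h=(\sqrt7-\sqrt3)/2$. Then $h$ is an algebraic unit, and
\begin{equation}\label{eq:h}
h^{-2}=\frac{5+\sqrt{21}}{2}=4-4\cos(\theta+\pi/3).
\end{equation}
Position $\T$ with an edge from $0$ to $\infty$, and with its horoball at $\infty$ at height $h$. The cells at $\infty$ project to a triangulation of $\mathbb{C}$ with sides of length $h$ and $\sqrt2h$. Its vertices are the edge-ends at $\infty$. Rotate so that the positive real axis bisects the angle $\theta$ at $0$. By \eqref{eq:edge}, the two cube triangles at $0$ occupy the sectors
$$\theta/2\le|\arg z|\le\theta/2+\pi/3,$$
and the tetrahedron triangle has vertices $0$ and $he^{\pm5\pi i/6}$.

The stabilizer $P$ of $\infty$ in $\Gamma$ acts simply transitively on the vertices. The sides of the cube triangles form a connected graph through all vertices. So $P$ is generated by the rotations of order three of the two cube triangles at $0$, and it is a $(3,3,3)$ group. One of these rotations composed with the inverse of the other is a shortest translation in $P$, and it takes $X(0)$ to $Z(0)$. Up to complex conjugation, these points are $\sqrt2he^{i\theta/2}$ and $\sqrt2he^{-i(\theta/2+\pi/3)}$. By \eqref{eq:h} their difference is $\omega$. Hence the translation subgroup of $P$ is $\Lambda=\mathbb{Z}[\omega]$.

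The group $P$ is also generated by $\Lambda$ and the rotation $r$ of the tetrahedron triangle at $0$. The element $s\in\Gamma$ that reverses the edge from $0$ to $\infty$ preserves the prism having it as a lateral edge, so $s(z)=h^2/z$. Since the edges of $\T$ form a connected graph, $\Gamma=\langle P,s\rangle$. Thus $\Gamma$ is generated by
\begin{equation}\label{eq:matrices}
t=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&\omega\\0&1\end{pmatrix},\quad
r=\begin{pmatrix}\omega^2&he^{5\pi i/6}\\0&1\end{pmatrix},\quad
s=\begin{pmatrix}0&h^2\\1&0\end{pmatrix}.
\end{equation}

\begin{prop}\label{prop:comm}
$Comm^+(\Gamma)=\Gamma$, and $Comm(\Gamma)$ is the full symmetry group of $\T$.
\end{prop}

\begin{proof}
The normalized trace of $(ts)^2$ is $-2-h^{-2}$, which is real and irrational. So $\Gamma$ is not arithmetic, and it has finite index in the discrete group $Comm^+(\Gamma)$. Since $\Hth/\Gamma$ has one cusp, $Comm^+(\Gamma)=\Gamma P'$, where $P'$ is the stabilizer of $\infty$ in $Comm^+(\Gamma)$. The group $P'$ acts on $\mathbb{C}$ by Euclidean isometries. Therefore $Comm^+(\Gamma)$ preserves the family of horoballs of $\T$.

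In a cell with vertex $\infty$, each face not containing $\infty$ lies on a hemisphere. Its radius is $h/\sqrt3$ for the tetrahedron, $h/\sqrt6$ for the cube, and $h/\sqrt7$ or $h\sqrt{2/7}$ for the prism. (In a regular ideal square with vertex $\infty$, the opposite vertex is the midpoint of the other two.) All these radii are less than $h$, so each horoball meets only the cells having its center as a vertex. Consequently two horoballs meet exactly when their centers are joined by an edge of $\T$.

It follows that $P'$ preserves the vertex set of our triangulation of $\mathbb{C}$. If $P'\ne P$, then $P'$ contains a nontrivial rotation about $0$, and hence one of order two or three. Such a rotation, or its inverse, takes the vertex $he^{5\pi i/6}$ to $he^{\pm\pi i/6}$. But $\theta/2<\pi/6<\theta/2+\pi/3$, and a cube triangle has altitude $h\sqrt{3/2}>h$. So the image lies in the interior of a cube triangle, a contradiction. Hence $Comm^+(\Gamma)=\Gamma$. The second claim follows because $\T$ has an orientation-reversing symmetry.
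\end{proof}

\section{Parabolic elements in $\Gamma$}\label{sect:parabolic}

We first restrict the possible meridians and express the restriction combinatorially. The last two propositions of this section then reduce the classification to three cases.

\begin{prop}\label{prop:meridian}
If a knot group $\GK$ has finite index in $\Gamma$, then a meridian of $\GK$ fixing $\infty$ is a shortest translation in $\Lambda$.
\end{prop}

\begin{proof}
The matrices \eqref{eq:matrices} have entries in the ring of integers $R$ of a number field, and their determinants are units. Let the meridian be $z\mapsto z+\mu$. If $\mu$ is not a unit of $\mathbb{Z}[\omega]$, it lies in a prime $\mathfrak{p}$ of $R$. The meridian normally generates $\GK$, so $\GK$ has trivial image in $PGL(2,R/\mathfrak{p})$. A knot complement has one cusp, so $\Gamma=\GK P$, and the image of $\Gamma$ is upper triangular. This fails for $s$.
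\end{proof}

A \emph{marking} of $\sigma$ is a labeling of the edge-ends by $a,b,c$ with two properties. Both $X$ and $Z$ advance labels by $a\mapsto b\mapsto c\mapsto a$, and $X(d)=Z(d)$ whenever $d$ is labeled $a$. Each edge of a cube then has a \emph{type}, the pair consisting of the labels at its white and black ends. In terms of the cubes, the conditions are as follows.
\begin{itemize}
\item[(M1)] At each vertex the labels are $a,b,c$ in cyclic order. The type of $\sigma(e)$ is the reverse of the type of $e$.
\item[(M2)] If $e,e'$ are labeled $a,b$ at a common vertex $v$, then $\sigma(e),\sigma(e')$ are labeled $a,b$ at a common vertex $w$ of the opposite color.
\end{itemize}
In (M2) we write $v\sim w$. We write $v\to w$ if the edge $vw$ is labeled $c$ at $v$. By Figure \ref{fig:orders}, these arrows determine all labels. The mirror image of a marked gluing is marked by the reflected arrows.

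For any marked involution $\sigma$, the definition gives
\begin{equation}\label{eq:Y}
Y=X\text{ on ends labeled }c,\qquad Y=Z\text{ on ends labeled }b.
\end{equation}
So if $d$ is labeled $c$, its $Y$-cycle is $(d,X(d),Z^{-1}(d))$, with labels $c,a,b$. In particular, a marked involution automatically satisfies (G2).

In a marked gluing, each end $d$ labeled $a$ gives a closed curve on a cusp torus. It runs from $d$ to $X(d)=Z(d)$ along a side of a white cube triangle, and back along a side of a black one. We call these the \emph{marked curves}. By \S\ref{sect:rep}, they represent shortest translations.

\begin{prop}\label{prop:marking}
Suppose that $M_\sigma$ has one cusp. Then $\sigma$ has at most one marking, and all its marked curves have the same slope. If $M_\sigma$ is a knot complement in $\Sth$, then $\sigma$ has a marking, and the marked curves are meridians.
\end{prop}

\begin{proof}
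The edge-ends at $\infty$ form three $\Lambda$-orbits, which $X$ and $Z$ permute cyclically in the same way. The vector $Z(d)-X(d)$ is a shortest translation. It is constant on each orbit and turns through $2\pi/3$ from one orbit to the next. So the three orbits correspond to the three pairs $\pm\mu$ of shortest translations. The equation $X(d)=Z(d)$ holds in $M_\sigma$ exactly when the corresponding pair lies in the peripheral lattice of $M_\sigma$.

This lattice has index $|\Omega|/3\ge4$ in $\Lambda$. Any two different pairs generate $\Lambda$, so the lattice contains at most one pair. If it contains one, then labeling that orbit $a$ gives the unique marking. For a knot complement, Proposition \ref{prop:meridian} supplies such a pair.
\end{proof}

For a one-cusped marked gluing, let $\widehat M_\sigma$ be the Dehn filling along the marked curves. For $e\in\Omega$, let $g_e$ be the following path. It starts at the center of the cube containing $e$, passes through the prism in which $e$ is a lateral edge, and ends at the center of the cube containing $\sigma(e)$. Thus $g_{\sigma(e)}=g_e^{-1}$.

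\begin{prop}\label{prop:relations}
Every path in $\widehat M_\sigma$ between centers of cubes is homotopic to a product of the $g_e$. Up to homotopy in $\widehat M_\sigma$:
\begin{itemize}
\item[(R1)] $g_e\,g_{f\sigma(e)}\,g_{f\sigma f\sigma(e)}=1$ for every $e$;
\item[(R2)] $g_e=g_{e'}$ if $e,e'$ are labeled $a,b$ at a common vertex.
\end{itemize}
\end{prop}

\begin{proof}
Homotope the path into $M_\sigma$ and make it transverse to the faces. A passage through a tetrahedron, from one face to another, can be pushed across the common edge of these faces. By \eqref{eq:edge} it becomes a passage through prisms and cubes that crosses only squares. This proves the first claim. The loop in (R1) lies in one prism, apart from segments that it retraces. For (R2), slide $g_e$ and $g_{e'}$ onto the edges $e$ and $e'$, and then toward the common vertex. This homotopes $g_eg_{e'}^{-1}$ to a marked curve.
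\end{proof}

We now begin the classification of marked gluings.

\begin{prop}\label{prop:mixed}
Every marked gluing has an edge of type $(a,b)$.
\end{prop}

\begin{proof}
Suppose not. Then no edge of $M_\sigma$ has ends labeled $a$ and $b$.

The edge-ends at a vertex of a tetrahedron form a $Y$-cycle, so they are labeled $a,b,c$ in cyclic order. Consider a prism glued to a face of a tetrahedron. At a vertex of this face, let $d$ be the lateral edge-end of the prism, and let $d'$ be the edge-end of the tetrahedron that leaves the face. By \eqref{eq:corner}, $d'=Y^{-1}X(d)$. With \eqref{eq:Y} this gives
\begin{equation}\label{eq:lateral}
\text{$d$ and $d'$ have the same label, and $d=d'$ if this label is $c$.}
\end{equation}

Name the vertices of a tetrahedron so that the cyclic orders of their neighbors are
$$A:(B,C,D),\quad B:(A,D,C),\quad C:(A,B,D),\quad D:(A,C,B).$$
Draw arrows along the ends labeled $c$, as for cubes. The arrows contain a cycle of length two, three or four.

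Suppose $A\to B\to A$. To avoid an edge labeled $a$ and $b$, we need $C\to D\to C$. Then $AC$ is labeled $a$ at both ends, and $BC$ is labeled $b$ at both ends. By \eqref{eq:lateral}, $AB$ is a lateral edge of a prism whose triangles are glued to $ACD$ and $BCD$. The lateral edges of this prism match the two faces, reversing their boundary orientations and taking $A$ to $B$. So they take $C$ to $C$. By \eqref{eq:lateral}, that lateral edge has labels $b$ and $a$, a contradiction.

Suppose the arrows run around the face $ABC$. Then $AD$, $BD$ and $CD$ have one and the same label, $a$ or $b$, at $A$, $B$ and $C$. Both $a$ and $b$ occur at $D$, which is again a contradiction.

So in every tetrahedron, after a rotation, $A\to C\to B\to D\to A$. Then $AB$ is labeled $b$ at both ends, and $CD$ is labeled $a$ at both ends. The edges $AC$ and $BD$ have labels $c$ and $b$, while $CB$ and $DA$ have labels $c$ and $a$. By \eqref{eq:lateral}, the three lateral labels at any prism triangle are $\{c,a,a\}$ or $\{c,b,b\}$.

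At $ABD$ they are $\{c,a,a\}$. The lateral edge labeled $c$ there is $AC$, whose other end is labeled $b$. So the opposite triangle of this prism has labels $\{c,b,b\}$. Its second $b$ lies on a lateral edge whose other end is labeled $a$, a final contradiction.
\end{proof}

Call a numbering of a cube \emph{folded} if $\sigma(56)=78$. Its image under $\phi$ is then folded too. In a folded numbering, the label of $56$ at $6$ equals the label of $78$ at $7$. According as this label is $c$, $a$ or $b$, conditions (M1) and (M2) give one of three \emph{kinds}:
\begin{itemize}
\item[($\alpha$)] $6\to5$ and $7\to8$, so that $67$ has type $(b,a)$;
\item[($\beta$)] $6\to7$, $7\to3$, $\sigma(26)=67$, and hence $2\to6$;
\item[($\gamma$)] $6\to2$, $7\to6$, $\sigma(37)=67$, and hence $3\to7$.
\end{itemize}
The reflection $\rho$ preserves kind $\alpha$ and exchanges kinds $\beta$ and $\gamma$. Note also that $23$ has type $(a,b)$ exactly when $2\to6$ and $3\to7$.

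Below, primes denote the vertices of a second numbered cube, which is allowed to be the same cube as the first.

\begin{prop}\label{prop:fold}
In a marked gluing the following hold.
\begin{enumerate}
\item If $\sigma(67)=2'3'$ and $67$ has type $(b,a)$, then $\sigma(26)=1'2'$, $\sigma(37)=3'4'$, and the primed numbering is folded. In particular, any numbering in which $23$ has type $(a,b)$ is folded.
\item If $23$ has type $(a,b)$ and the numbering has kind $\alpha$, then $f\sigma(67)$ has type $(b,a)$.
\item If $23$ and $14$ both have type $(a,b)$, then the numbering and its image under $\phi$ do not both have kind $\alpha$.
\item Some folded numbering has kind $\beta$ or $\gamma$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The two equations are (M2) at the vertices $6$ and $7$. They give the chain
$$5'6'\lk{f}1'2'\lk{\sigma}26\lk{f}37\lk{\sigma}3'4'\lk{f}7'8',$$
and (G1) forces $\sigma(5'6')=7'8'$.

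(2) Choose the primed numbering so that $\sigma(67)=2'3'$. Since $2\to6$ and $3\to7$, part (1) and (M1) give $1'\to2'$ and $4'\to3'$. Hence $f(2'3')=1'4'$ has type $(b,a)$.

(3) Otherwise, by (2), both $f\sigma(67)$ and $f\sigma(58)$ have type $(b,a)$. But $f(67)=58$, so by (G1) these two edges are exchanged by $\sigma$. This contradicts (M1).

(4) Let $k$ be the number of edges of type $(a,b)$. It is also the number of edges of type $(b,a)$, and $k>0$ by Proposition \ref{prop:mixed}. By (1), there are $k$ folded numberings in which $23$ has type $(a,b)$. Suppose that every folded numbering has kind $\alpha$. Then $67$ has type $(b,a)$ in each of them, so there are at most $k$ in all. Hence $23$ has type $(a,b)$ in every folded numbering. Applied to a folded numbering and its image under $\phi$, this contradicts (3).
\end{proof}

\section{Combinatorial verification}\label{sect:verify}

We describe two families of marked gluings and show that they give knot complements. We then show that there are no others, and finally count.

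\subsection{The gluings}\label{sect:families}
Each gluing uses two cubes $Q$ and $Q'$, and each cube has a folded numbering of kind $\beta$ or $\gamma$. Let $u$ be whichever of $26$ and $37$ is not paired with $67$. So $u=37$ for kind $\beta$, and $u=26$ for kind $\gamma$. Define $u'$ in $Q'$ in the same way.

\smallskip
\noindent\emph{Family $F$.} In each cube, $1\to5$, $2\to6$, $3\to7$ and $4\to8$. The image of the numbering under $\phi$ also has kind $\beta$ or $\gamma$. Thus $58$ is paired with one of $48$ and $15$, and $\sigma$ pairs the other one, $\bar u$, with $u$. The two cubes are joined by
\begin{equation}\label{eq:F}
\sigma(12)=2'3',\quad \sigma(23)=3'4',\quad \sigma(34)=1'4',\quad \sigma(14)=1'2'.
\end{equation}

\noindent\emph{Family $H$.} In each cube, $1\to4$, $4\to1$, $2\to6$, $3\to7$, $5\to6$ and $8\to7$. The two cubes are joined by
\begin{equation}\label{eq:H}
\sigma(12)=4'8',\quad \sigma(23)=5'8',\quad \sigma(34)=1'5',\quad \sigma(u)=1'4',
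\end{equation}
and by the same equations with the two cubes exchanged.

\smallskip
Define the \emph{kind} of an edge of type $(a,b)$ to be the kind of the numbering in which it is called $23$. In family $F$, the edges of type $(a,b)$ are $23,2'3',14,1'4'$. We write $F(\epsilon_1\epsilon_2\epsilon_3\epsilon_4)$ for the gluing in which they have kinds $\epsilon_1,\dots,\epsilon_4\in\{\beta,\gamma\}$. In family $H$, they are $23$ and $2'3'$, and we write $H(\epsilon_1\epsilon_2)$. Erasing the primes in \eqref{eq:H} gives an involution $H_0(\epsilon)$ on the edges of a single cube.

\begin{figure}[ht]
\begin{tabular}{|l|c|c|c|c|}
\hline
 & $v$ & edges $a,b$ at $v$ & $w$ & edges $a,b$ at $w$\\
\hline
kind $\beta$ & $6$ & $56,\ 26$ & $7$ & $78,\ 67$\\
kind $\gamma$ & $6$ & $67,\ 56$ & $7$ & $37,\ 78$\\
\hline
family $F$ & $1$ & $14,\ 12$ & $2'$ & $1'2',\ 2'3'$\\
 & $2$ & $12,\ 23$ & $3'$ & $2'3',\ 3'4'$\\
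 & $3$ & $23,\ 34$ & $4'$ & $3'4',\ 1'4'$\\
 & $4$ & $34,\ 14$ & $1'$ & $1'4',\ 1'2'$\\
\hline
family $H$ & $1$ & $12,\ 15$ & $4'$ & $4'8',\ 3'4'$\\
 & $2$ & $12,\ 23$ & $8'$ & $4'8',\ 5'8'$\\
 & $3$ & $23,\ 34$ & $5'$ & $5'8',\ 1'5'$\\
\hline
\end{tabular}
\caption{\label{fig:pairs} The pairs $v\sim w$. The first two rows apply in both cubes, and in family $F$ so do their images under $\phi$. The last three rows also apply with the cubes exchanged.}
\end{figure}

\begin{prop}\label{prop:knots}
Every member $\sigma$ of family $F$ or $H$ is a marked gluing, and $M_\sigma$ is a knot complement in $\Sth$.
\end{prop}

\begin{proof}
\emph{The marking.} Figure \ref{fig:pairs} pairs all sixteen vertices, white with black. In each row, $\sigma$ carries the edges labeled $a,b$ at $v$ to those labeled $a,b$ at $w$. The remaining ends, which are labeled $c$, are therefore matched among themselves. This gives (M1) and (M2), and hence (G2).

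\emph{The prisms.} In family $F$, two orbits of $\langle\sigma,f\rangle$ are
\begin{gather*}
12\lk{f}56\lk{\sigma}78\lk{f}34\lk{\sigma}1'4'\lk{f}2'3'\lk{\sigma}12,\\
58\lk{f}67\lk{\sigma}f(u)\lk{f}u\lk{\sigma}\bar u\lk{f}f(\bar u)\lk{\sigma}58 .
\end{gather*}
In family $H$, two orbits are
\begin{gather*}
12\lk{f}56\lk{\sigma}78\lk{f}34\lk{\sigma}1'5'\lk{f}4'8'\lk{\sigma}12,\\
58\lk{f}67\lk{\sigma}f(u)\lk{f}u\lk{\sigma}1'4'\lk{f}2'3'\lk{\sigma}58 .
\end{gather*}
In both families, exchanging the cubes gives the other two orbits. So (G1) holds.

\emph{The cusp.} Join two vertices if they are related by $\sim$, or if $\sigma$ matches their ends labeled $c$. The circuits of this $2$-valent graph correspond to the orbits of $\langle X,Z\rangle$, and so to the cusps.

For kind $\beta$, the white end of $u$ is $3$, and its black end $7$ is joined through $6$ to $2$. For kind $\gamma$, the black end of $u$ is $2$, and its white end $6$ is joined through $7$ to $3$. So for either kind, the white end of $u$ leads to $3$ and the black end leads to $2$. In family $F$, the white end of $\bar u$ likewise leads to $1$ and the black end to $4$. Writing dots for the resulting paths, we obtain the circuits
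\begin{align*}
F:&\quad 1\cdots2\sim3'\cdots4'\sim3\cdots4\sim1'\cdots2'\sim1,\\
H:&\quad 1\sim4'\cdots3\sim5'\cdots8'\sim2\cdots1'\sim4\cdots3'\sim5\cdots8\sim2'\cdots1 .
\end{align*}
Each contains all sixteen vertices. So $M_\sigma$ has one cusp.

\emph{The filling.} Consider the cycle $1234$ in family $F$, or the cycle $123485$ in family $H$. By (R2), $g_e$ is the same path from $Q$ to $Q'$ for all edges $e$ of this cycle. Collapse this path to a base point.

Relation (R1) for the first orbit above reads $g_{56}\,g_{34}\,g_{12}^{-1}=1$, so $g_{56}=g_{78}=1$. Now (R2) at $6$ and $7$ gives $g_{67}=g_{f(u)}=1$. In family $F$, the same argument at $5$ and $8$ gives $g_{58}=g_{f(\bar u)}=1$. In family $H$, the edge $58$ lies on the cycle, so $g_{58}=1$ already. In either family, (R1) for the second orbit now gives $g_u=1$.

The same reasoning applies to $Q'$, and this accounts for every pair $\{e,\sigma(e)\}$. By Proposition \ref{prop:relations}, $\widehat M_\sigma$ is simply connected. Hence it is $\Sth$.
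\end{proof}

\subsection{Completeness of the list}

\begin{prop}\label{prop:complete}
Every marked gluing is isomorphic to a member of family $F$, to a member of family $H$, or to $H_0(\beta)$ or $H_0(\gamma)$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:fold}(4), some cube $Q$ has a folded numbering of kind $\beta$ or $\gamma$. The list is closed under mirror images, so we may assume the kind is $\beta$. Thus $2\to6\to7\to3$ and $\sigma(26)=67$. Applying (G1) to the orbits of $67$ and $56$ gives
\begin{equation}\label{eq:forced}
\sigma(37)=f\sigma(58),\qquad \sigma(12)=f\sigma(34).
\end{equation}
There are three cases, according to the kind of the image of the numbering under $\phi$.

\emph{Case $\beta$.} Here $4\to8\to5\to1$ and $\sigma(48)=58$. By \eqref{eq:forced}, $\sigma(37)=15$. Since $7\to3$ and $5\to1$, (M1) gives $1\to5$ and $3\to7$.

\emph{Case $\gamma$.} Here $1\to5\to8\to4$ and $\sigma(15)=58$. By \eqref{eq:forced}, $\sigma(37)=48$. So the label of $37$ at $3$ equals the label of $48$ at $4$.

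If this label is $a$, then (M2) gives $\sigma(23)=34$. But $34$ is then labeled $c$ at $3$, while $23$ is labeled $b$ at $2$, contradicting (M1). If the label is $b$, then (M2) gives $\sigma(34)=14$. But $34$ is then labeled $c$ at $4$, while $14$ is labeled $a$ at $1$, again contradicting (M1). So the label is $c$, that is, $3\to7$ and $4\to8$.

\emph{Case $\alpha$.} Here $8\to7$ and $5\to6$, so $58$ has type $(b,a)$. Number the cube $Q'$ containing $\sigma(58)$ so that $\sigma(58)=2'3'$. Then $2'\to6'$ and $3'\to7'$. By Proposition \ref{prop:fold}(1), this numbering is folded, $\sigma(48)=1'2'$, and $\sigma(15)=3'4'$. By \eqref{eq:forced}, $\sigma(37)=1'4'$. The rest is forced in the following order.
\begin{itemize}
\item Since $7\to3$, we have $1'\to4'$. So $1'2'$ is labeled $a$ at $1'$, and $48$ is labeled $a$ at $4$. Thus $4\to1$, and (M2) gives $\sigma(34)=1'5'$.
\item By \eqref{eq:forced}, $\sigma(12)=4'8'$. Since $12$ is labeled $a$ at $2$, the edge $4'8'$ is labeled $a$ at $8'$. Thus $8'\to7'$, and (M2) gives $\sigma(23)=5'8'$.
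\item Since $\sigma(5'6')=7'8'$, we have $5'\to6'$. So $5'8'$ has type $(b,a)$ and $23$ has type $(a,b)$. Thus $3\to7$, and hence $4'\to1'$.
\item Now $4'8'$ is labeled $a$ at $4'$, so $12$ is labeled $a$ at $1$. Thus $1\to4$.
\end{itemize}
Applying (G1) to the orbit of $23$ gives $\sigma(14)=f\sigma(6'7')$. Since $14$ has type $(c,c)$, Proposition \ref{prop:fold}(2) shows that the numbering of $Q'$ does not have kind $\alpha$. So it has kind $\beta$ or $\gamma$, and $\sigma(14)=u'$.

We have now determined $\sigma$ on all edges of $Q$ and $Q'$, so by connectedness there are no other cubes. If $Q'\ne Q$, the gluing belongs to family $H$. If $Q'=Q$, the two numberings agree, because $23$ is the only edge of $Q$ of type $(a,b)$. The gluing is then $H_0(\beta)$.

\smallskip
It remains to finish cases $\beta$ and $\gamma$, in which $Q$ is as described in family $F$. Number the cube $Q'$ containing $\sigma(12)$ so that $\sigma(12)=2'3'$. Applying (M2) at $2$, $3$ and $4$ in turn gives \eqref{eq:F}, together with the arrows $1'\to5'$, $2'\to6'$, $3'\to7'$ and $4'\to8'$.

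Only one face of $Q$ carries no arrow along its sides. So if $Q'=Q$, the two numberings would agree or differ by $\phi$. Either way, \eqref{eq:F} would not define an involution. Hence $Q'\ne Q$.

By Proposition \ref{prop:fold}(1) and (3), the numbering of $Q'$ is folded, and either it or its image under $\phi$ has kind $\beta$ or $\gamma$. So the three cases above apply to $Q'$, possibly after using $\phi$ and $\rho$. Case $\alpha$ is excluded, since it forces arrows along a side of the face $1'2'3'4'$. Thus $Q'$ is also as described in family $F$, and the gluing belongs to that family.
\end{proof}

\subsection{Conjugacy classes}
By Propositions \ref{prop:marking} and \ref{prop:complete}, every knot complement covering $\Hth/\Gamma$ comes from $F$, $H$ or $H_0$. The manifold of $H_0(\epsilon)$ is doubly covered by that of $H(\epsilon\epsilon)$, and its marked curves lift. So its filling along the marked curves is doubly covered by $\Sth$, and is not simply connected. By Proposition \ref{prop:marking}, it is not a knot complement in $\Sth$.

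Proposition \ref{prop:marking} also shows that an isomorphism between members of $F$ and $H$ preserves the marking. It therefore preserves the number of edges of type $(a,b)$, and their kinds. There are four such edges in family $F$ and two in family $H$, so the families are disjoint.

In family $H$, exchanging the cubes exchanges $\epsilon_1$ and $\epsilon_2$. In family $F$, take $Q'$ as the first cube and take $Q$, renumbered by $\phi$, as the second. This preserves \eqref{eq:F} and permutes $\epsilon_1,\dots,\epsilon_4$ cyclically. Hence every member is isomorphic to one of the nine gluings in Figure \ref{fig:list}.

The number of edges of kind $\beta$ distinguishes the gluings within each family, except for $F(\beta\beta\gamma\gamma)$ and $F(\beta\gamma\beta\gamma)$. These two also differ: only in the second do the two edges of type $(a,b)$ in each cube have the same kind. Finally, passing to the mirror image exchanges the kinds $\beta$ and $\gamma$. By Proposition \ref{prop:comm}, this is the only further identification made by $Comm(\Gamma)$.

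\begin{figure}[ht]
\begin{tabular}{|c|c|c|}
\hline
knot complement & gluing & mirror image\\
\hline
1 & $F(\beta\beta\beta\beta)$ & $F(\gamma\gamma\gamma\gamma)$\\
2 & $F(\beta\beta\beta\gamma)$ & $F(\beta\gamma\gamma\gamma)$\\
3 & $F(\beta\beta\gamma\gamma)$ & itself\\
4 & $F(\beta\gamma\beta\gamma)$ & itself\\
5 & $H(\beta\beta)$ & $H(\gamma\gamma)$\\
6 & $H(\beta\gamma)$ & itself\\
\hline
\end{tabular}
\caption{\label{fig:list} The knot complements commensurable with $\Hth/\Gamma$.}
\end{figure}

Together with Proposition \ref{prop:knots}, this proves the lemma used in \S\ref{sect:intro}.

\begin{lem}\label{lem:main}
\begin{enumerate}
\item The finite index subgroups of $\Gamma$ whose quotients are knot complements in $\Sth$ form nine conjugacy classes in $\Gamma$. Each has index $24$, and its quotient consists of two cubes, two tetrahedra and four prisms.
\item These subgroups form six conjugacy classes in $Comm(\Gamma)$.
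\end{enumerate}
\end{lem}

The lemma also shows that this class cannot supply an infinite family of commensurable knot complements. Whether some other class does so remains open.

\end{document}
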